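\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The unramified local relative character]{The unramified local relative character of a strongly tempered hyperspherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
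\maketitle

\begin{abstract}
We compute, at almost all places, the unramified local relative character of a split, strongly tempered hyperspherical quadruple $(G,H,\iota,S)$ without anomaly. No polarization is assumed and no classification is used. The answer is a quotient $L(\frac12,\pi,\Theta)/L(1,\pi,\Ad)$, where the weights $\Theta$ are read off from the cocharacters of $H$ at which a piecewise linear function equals $1$. We also prove uniqueness of the associated Whittaker--Shintani functions for all parameters, and a formula of Casselman--Shalika type for them.
\end{abstract}

\section{Introduction}

\subsection{}
Let $G$ be a split connected reductive group over a number field $k$. Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} attach a period of automorphic forms to every hyperspherical $G$-variety. In the strongly tempered case its square should be $L(\frac12,\pi,\hat\rho)/L(1,\pi,\Ad)$, up to constants and finitely many local factors, for a representation $\hat\rho$ of the dual group. Such a formula rests on an unramified computation: at almost all places the local relative character of the spherical vectors must be the corresponding quotient of local $L$-factors.

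For the Gan--Gross--Prasad models this was proved in \cite{II,Liu,Xue,Boi}, and for ten further spherical varieties in \cite{WZ}. There are general formulas for spherical varieties \cite{Sak,SW}, but most strongly tempered hyperspherical varieties are not polarized. Mao, Wan and Zhang \cite{MWZ} list these varieties. Using the known cases and the theta correspondence, they treat all but one of their reductive entries and two of their four non-reductive tables, and they record the others as not computed. Loh \cite{Loh} has since evaluated Rankin--Selberg integrals for cases with $\hat\rho=\tau\oplus\tau^\vee$. For a non-polarized variety, even a general rule producing $\hat\rho$ has been missing; see the introduction of \cite{TWZ}. We carry out the computation uniformly, and the proof produces the weights of the $L$-factor.

Our starting point is Shen's work \cite{Shen} on Fourier--Jacobi models, which builds on \cite{CS,KMS}. Shen absorbs the Weil representation into an orbit problem by means of an isotropic subspace stable under a Borel subgroup. He then evaluates the open orbit integral through Iwahori-fixed vectors and rank one functional equations, and normalizes it by a degree bound and a specialization. We iterate the first device along Knop's local structure algorithm \cite{Kn2}. Two arguments then replace most of the explicit calculations. For large residue fields the open orbit integral is close to $1$, and this forces the relative character to have no zeros besides those of $L(1,\pi,\Ad)^{-1}$. Its poles are located by comparing a symmetry $q\mapsto q^{-1}$ with the specialization $q=1$.

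The factorization of a relative character into two open orbit integrals appears in \cite{II,WZ}, and the use of Weyl invariance against support in a cone appears in \cite{Sak}. The series (\ref{series}) is an instance of the monopole formula \cite{CHMZ}. The expectation that its terms with $d=1$ behave as free generators is due to Gaiotto and Witten \cite{GW}.

\subsection{}
A quadruple $(G,H,\iota,S)$ consists of $G$, a split connected reductive subgroup $H$, a homomorphism $\iota:\mathrm{SL}_2\to G$ commuting with $H$, and a symplectic representation $S$ of $H$. Let $\g=\bigoplus\g_i$ be the grading defined by $\iota$, let $L$ be the Levi subgroup with Lie algebra $\g_0$, and put
\[
U=\exp\bigoplus_{i<0}\g_i,\qquad V=S\oplus\g_{-1},\qquad Y=\g_0/\h\oplus V .
\]
The space $V$ is symplectic, and the Hamiltonian variety of the quadruple is $M\cong G\times^HY$. For a cocharacter $\lambda$ of $H$, let $|Y|_\lambda$ be the sum of the absolute values of the weights of $\lambda$ on $Y$, with multiplicities, and let
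\[
d(\lambda)=\tfrac12\big(|Y|_\lambda-|\h|_\lambda\big)\in\mathbb Z .
\]
We assume throughout:
\begin{enumerate}
\item[(H1)] $\dim Y\le\dim H+\rk G$, and the generic stabilizer of $H$ on $Y$ is connected.
\item[(H2)] For each root $\alpha$ of $H$, the space $V$ has a Lagrangian subspace over $k$ stable under the Levi subgroup $H_\alpha$ with roots $\pm\alpha$.
\item[(H3)] $d(\lambda)>0$ for all $\lambda\ne0$.
\end{enumerate}
Condition (H1) holds if $M$ is hyperspherical. Condition (H2) is what we mean by ``split and without anomaly''. It is automatic if no weight of $V$ is an odd multiple of $\alpha/2$. If $\pm\alpha/2$ are the only such weights, it asks that their multiplicity space be hyperbolic; this is a quadratic space, of even dimension when $M$ is anomaly-free in the sense of \cite{BZSV}. Condition (H3) is what we mean by ``strongly tempered''. It is equivalent to the absolute convergence of the integral in Theorem \ref{thmA} for $(L,H,1,V)$. A central torus acting trivially on $M$ has to be divided out first.

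Let $\cL$ be the finite set of dominant cocharacters $\lambda$ of $H$ with $d(\lambda)=1$. Let $\sigma_\lambda^L$ be the irreducible representation of $\hat L$ with extremal weight $\lambda$, and put
\[
\hat\rho_L=\bigoplus_{\lambda\in\cL}\sigma^L_\lambda .
\]
Define $\hat\rho_G$ in the same way, and let $\Theta_L$ be the multiset of weights of $\hat\rho_L$.

Let $F$ be a completion of $k$ with residue field $\mathbb F_q$. Put $t=q^{-1/2}$ and $[G]=q^{-\dim G}|G(\mathbb F_q)|$. Let $\Gamma_\chi$ be the zonal spherical function of the unramified representation $\pi_\chi$, and $\phi_0$ the unramified vector of the Weil representation $\omega$ of $HU$. The remaining notation is fixed in \textbf{Section \ref{sec2}}. The following theorems hold at all but finitely many places.

\begin{thm}\label{thmA}
Suppose $\iota=1$. For every unitary unramified $\chi$,
\[
\int_{H(F)}\Gamma_\chi(h)\ip{\omega(h)\phi_0}{\phi_0}\,dh=\frac{[H]}{[G]}\cdot\frac{L(\frac12,\pi_\chi,\hat\rho_G)}{L(1,\pi_\chi,\Ad)} .
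\]
Moreover $\dim\hat\rho_G=\dim G-\rk G+2\rk H$.
\end{thm}

For $\iota\neq1$ the integral over $HU$ need not converge. As in \cite{SV,BZSV}, the relative character is then a Plancherel density, which amounts to reading the integral as a distribution in $\chi$.

\begin{thm}\label{thmB}
Let $\iota$ be arbitrary. Elements of $\Theta_L$ that are conjugate under the Weyl group $W$ of $G$ have equal multiplicities. Let $\Theta$ be the resulting $W$-invariant multiset supported on $W\Theta_L$, and put $L(\frac12,\pi_\chi,\Theta)=\prod_{\theta\in\Theta}(1-te^\theta(\chi))^{-1}$. Then for every $\xi$ in the spherical Hecke algebra,
\[
\int_{HU(F)}\xi(h^{-1})\ip{\omega(h)\phi_0}{\phi_0}\,dh=\frac{[H]}{[G]}\int\hat\xi(\chi)\,\frac{L(\frac12,\pi_\chi,\Theta)}{L(1,\pi_\chi,\Ad)}\,d\mu(\chi).
\]
\end{thm}

\begin{thm}\label{thmC}
The spherical vectors in $\cS=\mathrm{ind}_{HU}^G\,\omega$ form a free module of rank one over the spherical Hecke algebra, generated by the basic vector $\Phi_0$. Hence for every unramified $\chi$, unitary or not, there is a unique Hecke eigenfunctional $\Omega_\chi$ on $\cS^K$ with $\Omega_\chi(\Phi_0)=1$. There are an Iwahori-fixed vector $\Psi_1$ and a decomposition $\Theta=\Theta^+\sqcup-\Theta^+$ such that for dominant $\lambda$
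\[
\Omega_\chi(e_K\varpi^\lambda\Psi_1)=\frac{\delta^{1/2}(\varpi^\lambda)}{W(t^2)}\sum_{w\in W}w\left(e^{-\lambda}\frac{\prod_{\theta\in\Theta^+}(1-te^\theta)}{\prod_{\alpha>0}(1-e^{\alpha^\vee})}\right)(\chi).
\]
\end{thm}

The conjecture on Whittaker induction in \cite[\S4.2.2]{BZSV}, as stated in \cite{TWZ}, predicts that $\Theta$ is the multiset of weights of $\hat\rho_G$. After Theorem \ref{thmB} this is a comparison of two explicit finite multisets. It holds if $\iota=1$, and if the elements of $\cL$ are minuscule and pairwise non-conjugate in $G$. We check one further family in \textbf{Section \ref{sec11}}. We do not have a uniform proof of this comparison, and we do not go through the tables of \cite{MWZ} entry by entry.

\textbf{Section \ref{sec3}} reduces a quadruple to a torus through a chain of open orbits, and \textbf{Section \ref{sec4}} defines the corresponding integral. \textbf{Section \ref{sec5}} contains two lemmas on Iwahori-fixed vectors. For $\iota=1$ we factor the relative character in \textbf{Section \ref{sec6}}, prove uniqueness in \textbf{Section \ref{sec7}}, and evaluate it in \textbf{Section \ref{sec8}}. The functional equations of \textbf{Section \ref{sec9}} extend the result to all $\iota$ in \textbf{Section \ref{sec10}}. \textbf{Section \ref{sec11}} gives examples, among them the reductive case left open in \cite{MWZ}.

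\section{Notation}\label{sec2}

Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $\psi$ an additive character of conductor $\cO$. We make finitely many constructions over $k$. We discard the places where one of them has bad reduction, and those where $q$ is even or below a fixed bound. In analytic statements a group stands for its $F$-points. Haar measures are left invariant and give volume $1$ to the $\cO$-points.

\medskip\noindent(A) \textbf{Groups.}
Let $(\mathsf e,\mathsf h,\mathsf f)$ be the $\mathfrak{sl}_2$-triple of $\iota$, and $(\ ,\ )$ a nondegenerate invariant form on $\g$. Fix a Borel subgroup $B=TN$ for which $\mathsf h$ is dominant. Let $\Sigma$ be the set of roots, $w_0$ the longest element of $W$, and $W(x)$ the Poincar\'e polynomial, so that $[G]=(1-t^2)^{\rk G}W(t^2)$. Let $\delta$ and $\delta_P$ be the modulus characters of $B$ and of a parabolic subgroup $P$. Let $K=G(\cO)$, let $J\subset K$ be the preimage of $B(\mathbb F_q)$, and let $e_K,e_J$ be the averaging operators. Let $T_H$ be a split maximal torus of $H$, with Weyl group $W_H$.

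\medskip\noindent(B) \textbf{Characters.}
Let $\Lambda=X_*(T)$ and $A=\mathbb C[\Lambda]$. We view $A$ as a ring of functions on the compact torus $\hat T_c$ of unitary unramified characters, by $e^\lambda(\chi)=\chi(\varpi^\lambda)$. With $d\chi$ of mass $1$, put
\[
c=\prod_{\alpha>0}\frac{1-t^2e^{\alpha^\vee}}{1-e^{\alpha^\vee}},\qquad d\mu=\frac{W(t^2)}{|W|}\,|c|^{-2}d\chi .
\]

\medskip\noindent(C) \textbf{Representations.}
Let $\omega$ be the smooth irreducible representation of the Heisenberg group of $V$ with central character $\psi$, and $\phi_0$ a unit vector fixed by $V(\cO)$. The group $U$ acts through the Heisenberg group of $\g_{-1}$, with $\exp X$ acting by $\psi((\mathsf e,X))$ for $X\in\g_{\le-2}$. Each $g\in\mathrm{Sp}(V)$ has a unique unitary lift $s(g)$ to $\omega$ with $\ip{s(g)\phi_0}{\phi_0}>0$. We have
\begin{equation}\label{weil}
\begin{gathered}
\ip{s(\varpi^\lambda)\phi_0}{\phi_0}=t^{|V|_\lambda/2},\\
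|\ip{s(g)\omega(x)\phi_0}{\omega(y)\phi_0}|\le\ip{s(g)\phi_0}{\phi_0}\quad(x,y\in V).
\end{gathered}
\end{equation}
Indeed, the Cartan decomposition reduces these assertions to diagonal $g$ in a Schr\"odinger model. There the coefficient is a fixed multiple of the integral of a character over an intersection of two lattice cosets.

\begin{lem}
The map $s$ is a representation of $H(F)$.
\end{lem}
\begin{proof}
By the Schr\"odinger model, $s$ is multiplicative on the stabilizer of two complementary Lagrangians over $\cO$. So it is multiplicative on $T_H$ and, by (H2), on each $H_\alpha$. Since $s(k_1gk_2)=s(k_1)s(g)s(k_2)$ for integral $k_1,k_2$, it is multiplicative on the normalizer of $T_H$.

The metaplectic double cover splits uniquely over unipotent subgroups. On a root subgroup this splitting differs from $s$ by a $T_H$-invariant character, so it equals $s$. We thus have compatible splittings over the normalizer of $T_H$ and over the standard parabolic subgroups of semisimple rank one. By Tits's theorem \cite[II.1.7]{Se}, $H(F)$ is the amalgam of these subgroups along their intersections. The resulting splitting agrees with $s$ on $T_H$ and on $H(\cO)$, which is generated by $T_H(\cO)$ and the $H_\alpha(\cO)$. Hence it equals $s$.
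\end{proof}

We write $\omega(h)=s(h)$. Let $\cS$ be the space of smooth functions $\Phi:G\to\omega$, compactly supported modulo $HU$, with $\Phi(hg)=\omega(h)\Phi(g)$ for $h\in HU$. The group $G$ acts by right translation, and the inner product is the integral over $HU\backslash G$. The basic vector $\Phi_0\in\cS^K$ is supported on $HUK$, and $\Phi_0(1)=\phi_0$.

\medskip\noindent(D) \textbf{Functions.}
For a function $\varphi$ on $G$ we put
\[
\hat\varphi=\sum_{\lambda\in\Lambda}e^\lambda\int_{\varpi^\lambda T(\cO)N}\varphi(b)\delta^{1/2}(b)\,db ,
\]
a formal series, whenever each integral converges absolutely. On the spherical Hecke algebra this is the Satake isomorphism onto $A^W$. For $a=\hat\xi$ and $\Phi\in\cS^K$ we put $a\Phi=\int\xi(g)g^{-1}\Phi\,dg$. The left side of Theorem \ref{thmB} is then $\ip{a\Phi_0}{\Phi_0}$.

\section{Chains of open orbits}\label{sec3}

A \emph{step} attaches three things to a quadruple: a dominant character $\nu$ of $T$; the parabolic subgroup $P=G'N_P$ whose radical has the roots $\alpha$ with $\ip\nu{\alpha^\vee}>0$; and a quadruple $(G',H',1,V')$ with $H'\subset H$ and $\nu|_{H'}=1$. Objects attached to the new quadruple carry a prime. For the moment $H$ and $H'$ may be disconnected. There are three kinds of steps.

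\medskip\noindent\textbf{Step U.} Let $P$ be opposite to $LU$, let $\nu=\det\Ad|_{\n_P}$, and let $(G',H',V')=(L,H,V)$. The character $\nu$ is trivial on the connected group $H$ because each $\g_i$ is a self-dual $H$-module. The function $f(uln)=\nu(l)$ extends to a regular function on $HU\backslash G$ which vanishes exactly outside the big cell.

\medskip\noindent\textbf{Step X.} Here $\iota=1$, and $X=H\backslash G$ is affine. Choose a $B$-eigenfunction $f\in k[X]$, of weight $\nu$, with $P$ as small as possible. By the local structure theorem \cite{BLV}, \cite[\S2]{Kn1}, we have $X_f\cong X'\times N_P$ for a $G'$-stable subvariety $X'$ on which $G'_{\rm der}$ acts trivially. Conjugating by $G(k)$, we may assume that the base point is a general point of $X'$. Its stabilizer $H'$ in $G'$ acts trivially on $X'$. Put $V'=V$.

\medskip\noindent\textbf{Step V.} Here $\iota=1$ and $H\supset G_{\rm der}$. Call a $B\cap H$-eigenvector $v\in V$ \emph{admissible} if twice its weight, restricted to $(T\cap H)^\circ$, is neither zero nor a root. Choose such a $v$, extend its weight to a character $\nu$ of $T$, and put
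\[
Q=P\cap H,\qquad E=\h v=kv\oplus\bar\n_Pv .
\]
Admissibility gives $\ip v{\h v}=0$. Since $2\ip{X_1v}{X_2v}=-\ip v{[X_1,X_2]v}$, the $Q$-stable space $E$ is isotropic. Let $x_0$ be a lowest weight vector of weight $-\nu$ with $\ip v{x_0}=1$, and put $E^-=\h x_0$. The pairing $\n_P\times\bar\n_P\to k$ given by $\nu([X_1,X_2])$ is perfect, so $E^-$ is dual to $E$. Put
\[
H'=\ker(\nu|_{G'\cap H}),\qquad V'=E^\perp/E\cong(E\oplus E^-)^\perp .
\]
In $V/E^\perp$, the $N_P$-orbit of $x_0$ is free and open in the hyperplane $\ip v\cdot=1$. It is also closed, as $N_P$ is unipotent. Hence $\{\ip v\cdot\neq0\}$ is a single $Q$-orbit, with stabilizer $H'$.

\medskip
A \emph{chain} consists of Step U, then Step X, and then Step V repeated until $H$ is finite.

\begin{pro}\label{chain}
Along a chain, an admissible vector exists whenever $H\supset G_{\rm der}$ and $\dim H>0$. Every chain ends with $(T,1,1,0)$. In each step $H'$ is connected and $d'$ is the restriction of $d$. The variety $X$ of Step X has an open $B$-orbit.
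\end{pro}

\begin{proof}
Put $\mathrm{ex}=\dim H+\rk G-\dim Y$. Step U changes neither $d$ nor $\mathrm{ex}$. For $\iota=1$ we have $2d=2|\g/\h|-|\g|+|V|$. As $H'$-modules, and up to trivial summands, $\g/\h$ in Step X and $E^-$ in Step V are isomorphic to $\n_P$. So in both cases $d'$ is the restriction of $d$. Counting dimensions, Step V preserves $\mathrm{ex}$, and Step X increases it by $2(\dim X'-\dim G'/H')$. Thus $\mathrm{ex}\ge0$ and (H3) hold all along.

Suppose that $H\supset G_{\rm der}$, that $\dim H>0$, and that no vector is admissible. Then each nontrivial constituent of $V$ is the standard representation of a simple factor $\mathfrak{sp}_{2n_i}$ of $\h$, occurring say $m_i$ times. By (H3), $\h$ is the sum of these factors and $m_i>2n_i$. So $\dim V\ge2\dim H$, and $\mathrm{ex}=\dim H+\rk H-\dim V<0$. This is a contradiction.

A chain therefore ends with some $(T,H_*,1,V_*)$ with $H_*$ finite, and there $\mathrm{ex}=-\dim V_*$. Hence $V_*=0$ and $\dim X'=\dim G'/H'$. The latter gives the open orbit.

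Next we show that $H_*=1$. By Step U we may assume $\iota=1$. In Steps X and V, the variety $M=G\times^H(\g^*\times_{\h^*}V)$ has an open subset isomorphic to $P\times^{H'}(\mathfrak p^*\times_{\h'^*}V')$, compatibly with the action and the moment map of $P$. In Step X it is the preimage of the open $P$-orbit. In Step V we use
\[
M=P\times^Q(\mathfrak p^*\times_{\mathfrak q^*}V),\qquad \{x\in V:\ip vx\ne0\}=Q\times^{H'}(x_0+E^\perp).
\]
On $x_0+E^\perp$ the moment map of $H'$ is that of $V'$. Translation by $z\in E$ adds $X_1\mapsto\ip{X_1x_0}z$ to the moment map of $Q$, and this identifies $E$ with $(\mathfrak q/\h')^*$. So $x_0+E^\perp\cong\mathfrak q^*\times_{\h'^*}V'$, as required.

Iterating, the preimage $M_{\mathfrak b}$ of $\n^\perp\cong\mathfrak b$ under the moment map has an open subset $B/H_*\times\mathfrak t^*$. At a point of it with regular second coordinate, the moment is regular semisimple with centralizer in $B$. The stabilizer in $G$ of that point is then isomorphic to $H_*$. The map $G\times^BM_{\mathfrak b}\to M$ is a base change of the Grothendieck--Springer map, so it is \'etale at such points. Thus $H_*$ is the generic stabilizer, and $H_*=1$ by (H1).

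Finally $(G'\cap H)/H'\cong\mathbb G_m$ in Step V, so connectedness propagates backwards along the chain.
\end{proof}

From now on we fix $f$ in Step X so that $X_f$ is the open $B$-orbit and $-w_0\nu=\nu$. This is possible because the ideal of the complement contains a $B$-eigenfunction, and because $k[X]$ contains the dual of each of its irreducible submodules. The conjugation in Step X is applied to $H$ and $\iota$ together. It is integral at almost all places, so it does not affect the theorems.

\section{The open orbit integral}\label{sec4}

Fix a step. In Steps U and X let $r:\omega\to\omega'$ be the identity. In Step V write $\omega=C_c^\infty(E^-)\otimes\omega'$, and let $r$ be evaluation at $x_0$. Then
\[
r\circ\omega(h)=\delta_P^{-1/2}(h)\,\omega'(h)\circ r\qquad(h\in H').
\]
In Step V this holds because $|\det h|_{E^-}|=\delta_P(h)$. In the other steps $\delta_P$ is trivial on $H'$. For $\Phi\in\cS$ put
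\[
\tilde\Phi(l,n)=\delta_P^{1/2}(l)\,r(\Phi(ln))\qquad(l\in G',\ n\in N_P).
\]
We call $\val\nu(l)$ the \emph{level} of $l$, and $\ip\nu\lambda$ the level of $\lambda\in\Lambda$.

\begin{lem}\label{step}
Let $\kappa=[G'][H]/([G][H'])$.
\begin{enumerate}
\item $\ip\Phi\Psi=\kappa\int_{H'\backslash G'}\int_{N_P}\ip{\tilde\Phi(l,n)}{\tilde\Psi(l,n)}\,dn\,dl$.
\item There are operators $\tau_j$ on $\cS$ which cut $\tilde\Phi$ down to the levels $\ge j$. We have $\tau_j\Phi=\Phi$ for $j\ll0$. If $\pi_j=\tau_j-\tau_{j+1}$, then $\Phi\mapsto\tilde\Phi$ maps $\cS^\circ=\sum_j\pi_j\cS$ onto $\cS'\otimes C_c^\infty(N_P)$.
\item $\tau_0\Phi_0=\Phi_0$ and $\widetilde{\pi_0\Phi_0}=\Phi_0'\otimes1_{N_P(\cO)}$.
\end{enumerate}
\end{lem}
\begin{proof}
In the three cases, $\cS$ consists of the smooth compactly supported half-densities with values in a $P$-equivariant unitary bundle over $HU\backslash G$, $H\backslash G$ and $(V/E^\perp)\times^QP$ respectively. Each of these varieties carries a function $f$ of weight $\nu$, which we normalize to be $1$ at the base point. In Step V it is $(x,p)\mapsto\ip vx\nu(p)$.

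The locus $f\ne0$ is the orbit $H'\backslash P$. Since $B\cap H'$ is split, connected and solvable, $P(F)$ is transitive on the $F$-points of this locus and $P(\cO)$ on its $\cO$-points. The map $\Phi\mapsto\tilde\Phi$ is restriction to the orbit, whose complement has measure zero. This gives (1) up to a constant.

Let $\tau_j$ be multiplication by the characteristic function of $\val f\ge j$. The set $\val f=j$ is open, closed and contained in the orbit, which gives (2). The vector $\Phi_0$ is $P(\cO)$-invariant, is supported on integral points, and has the value $\phi_0'$ at the base point. This gives (3). The constant in (1) is then the proportion of $\mathbb F_q$-points with $f\neq0$, which is $\kappa$.
\end{proof}

In Step V, the vector $(\tau_j\Phi)(p)$ is the average of $\omega(xv)\Phi(p)$ over $x\in\nu(p)\varpi^{-j}\cO$. In all cases $\tau_jb=b\,\tau_{j+\val\nu(b)}$ for $b\in B$.

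For $\Phi\in\cS^\circ$ put $\cR\Phi=\int_{N_P}\tilde\Phi(\cdot,n)\,dn\in\cS'$, and let $\cR_j=\cR\pi_j$. Each $\cR_j$ maps $\cS^K$ to $\cS'^{K'}$. By Lemma \ref{step}(1),
\begin{equation}\label{unfold}
\delta_P^{1/2}(l)\int_{N_P}\ip{ln\Phi}\Psi\,dn=\kappa\,\ip{l\,\cR\Phi}{\cR\Psi}\qquad(\Phi,\Psi\in\cS^\circ,\ l\in G').
\end{equation}
If $\tilde\Phi$ and $\tilde\Psi$ are pure tensors with nonnegative second factors, the integrand has constant phase. Then (\ref{unfold}) also holds with absolute values.

Now fix a chain, with characters $\nu_1,\nu_2,\dots$. Write $\lambda>0$ if the first nonzero number among the $\ip{\nu_i}\lambda$ is positive. Positive coroots are positive in this sense. Define a ring $\cA$ of formal series recursively. At the end of the chain it is $A$. At an earlier stage it consists of the sums $\sum_{j\ge j_0}x_j$, with $x_j\in\cA'$ supported in level $j$. This ring of iterated Laurent series is a domain. Any power series in an element with positive support converges in it, each coefficient being a finite sum.

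Let $\epsilon:\omega\to\mathbb C$ be the composite of the maps $r$, and put
\[
\ell(\Phi)=\widehat{\epsilon\circ\Phi},\qquad Z=\ell(\Phi_0),\qquad Z_0=Z\prod_{\alpha>0}(1-t^2e^{\alpha^\vee})^{-1}.
\]

\begin{pro}\label{ell}
The function $\epsilon\circ\Phi$ has compact support on each set $\varpi^\lambda T(\cO)N$, and
\begin{equation}\label{rec}
\ell(\Phi)=\sum_j\ell'(\cR_j\Phi)\in\cA,
\end{equation}
the $j$-th term being the part of level $j$. The series $Z-1$ has positive support, and $\ell(\cS)\supset A$. Moreover $\ell(b\Phi)=\delta^{1/2}(b)e^{-\lambda}\ell(\Phi)$ for $b\in\varpi^\lambda T(\cO)N$, and $\ell(a\Phi)=a\,\ell(\Phi)$ for $a\in A^W$, $\Phi\in\cS^K$.
\end{pro}
\begin{proof}
Write $B=B'N_P$ and integrate over $N_P$ first. The assertions before ``moreover'' follow from Lemma \ref{step} by induction along the chain, starting from $\cS=C_c^\infty(T)$. The others follow from a change of variables and the Iwasawa decomposition.
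\end{proof}

\section{Iwahori-invariant vectors}\label{sec5}

We use three standard facts.
\begin{enumerate}[(i)]
\item In any smooth representation, the $J$-invariants map bijectively to the coinvariants under $T(\cO)N$ \cite[Theorem 7.9]{BK}. In particular $\ell(\cS^J)\supset A$, and $\varphi\mapsto\hat\varphi$ is injective on $C_c(J\backslash G/K)$.
\item The center of the Iwahori--Hecke algebra is $A^W$. It acts compatibly with (i) and with the Satake isomorphism, and over its fraction field the algebra becomes a matrix algebra \cite{HKP}.
\item A spherical Hecke function satisfies $\xi(1)=\int\hat\xi\,d\mu$, and for dominant $\lambda$ we have Macdonald's formula \cite{Mac}
\begin{equation}\label{mac}
\Gamma_\chi(\varpi^\lambda)=\frac{\delta^{1/2}(\varpi^\lambda)}{W(t^2)}\sum_{w\in W}w(\bar c\,e^\lambda).
\end{equation}
\end{enumerate}

\begin{lem}\label{inv}
Let $\varphi\in C_c(J\backslash G/K)$ and $\varphi^\natural(g)=\int_K\varphi(kg)\,dk$. Then
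\[
\widehat{\varphi^\natural}=W(t^2)^{-1}\sum_ww(\bar c\,\hat\varphi),\qquad\varphi(1)=\int_{\hat T_c}\hat\varphi\,c^{-1}d\chi .
\]
\end{lem}
\begin{proof}
For dominant $\lambda$ we have $J\varpi^\lambda K=N(\cO)\varpi^\lambda K$. For the characteristic function of this set the first formula is (\ref{mac}). Both sides are $A^W$-linear in $\varphi$, and the dominant monomials span $A$ over the fraction field of $A^W$. By (i), the first formula follows in general. Apply (iii) to $\varphi^\natural$ to get the second.
\end{proof}

Put $\gamma(b)=\int e^\lambda c^{-1}d\chi$ for $b\in\varpi^\lambda T(\cO)N$. This function is bounded, and it vanishes unless $-\lambda$ is a sum of positive coroots. Summing Lemma \ref{inv} over double cosets gives
\begin{equation}\label{inv2}
\varphi(1)=\int_B\varphi(b)\gamma(b)\delta^{1/2}(b)\,db
\end{equation}
for every function $\varphi$ on $J\backslash G/K$ for which the integral converges absolutely.

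\begin{lem}\label{cs}
Suppose $\cS^K=A^W\Phi_0$, and let $\Psi\in\cS^J$. Then $\ell(\Psi)/Z$ is a rational function, and $e_K\Psi=a\Phi_0$ with
\[
a=W(t^2)^{-1}\sum_ww\big(c\,\ell(\Psi)/Z\big).
\]
\end{lem}
\begin{proof}
By (ii), the two-sided ideal generated by $e_K$ contains a nonzero central element $z$. So $z\Psi=\int\varphi(g)g\Phi_0\,dg$ for some $\varphi\in C_c(J\backslash G/K)$. Apply $\ell$ to this equation and to its image under $e_K$. We get $z\,\ell(\Psi)=\hat\varphi(\chi^{-1})Z$ and $za=\widehat{\varphi^\natural}(\chi^{-1})$. Now use Lemma \ref{inv}.
\end{proof}

\section{Factorization of the relative character}\label{sec6}

In this section and the next, the quadruple is any member of a chain with $\iota=1$. Put
\[
\cI(\Phi,\Psi)(\chi)=\int_B\ip{b\Phi}\Psi\,\chi\delta^{1/2}(b)\,db,\qquad I=\cI(\Phi_0,\Phi_0).
\]

\begin{pro}\label{fact}
The integral $\cI$ converges absolutely, and $I(\chi)$ is the integral of Theorem \ref{thmA}. The series $\ell(\Phi)$ is the Fourier series of a continuous function on $\hat T_c$, the sum (\ref{rec}) converges uniformly, and
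\begin{equation}\label{eqfact}
\cI(\Phi,\Psi)=\frac{[T][H]}{[G]}\,\ell(\Phi)\overline{\ell(\Psi)} .
\end{equation}
\end{pro}

We first need a majorant. Let $\Xi(g)=\ip{g\Phi_0}{\Phi_0}=\int_K\ip{\Phi_0(kg)}{\phi_0}\,dk\ge0$. Let $\cB$ be the set of $\Phi\in\cS$ supported on $HK$ whose values on $K$ lie in the absolutely convex hull of the vectors $\omega(x)\phi_0$, $x\in V$.

\begin{lem}\label{maj}
The integral $\int_B\Xi\,\delta^{1/2}db$ is finite, and it is $1+O(t)$ as $q\to\infty$. For $\Phi,\Psi\in\cB$ we have $|\ip{g\Phi}\Psi|\le\Xi(g)$. The set $\cB$ is stable under the $\tau_j$, and its $B$-translates span $\cS$.
\end{lem}
\begin{proof}
Since $\Xi$ is bi-$K$-invariant,
\begin{equation}\label{toH}
\int_B\Xi\,\chi\delta^{1/2}\,db=\int_G\Xi\,\Gamma_\chi\,dg=\int_H\Gamma_\chi(h)\ip{\omega(h)\phi_0}{\phi_0}\,dh .
\end{equation}
This holds first for $\chi=1$ by positivity, and then for all $\chi$ once convergence is known. The coset $H(\cO)\varpi^\lambda H(\cO)$ has volume $t^{-|\h|_\lambda}W_H(t^2)/W_{H,\lambda}(t^2)$, where $W_{H,\lambda}$ is the stabilizer of $\lambda$. By (\ref{weil}) and (\ref{mac}), its contribution is at most $t^{d(\lambda)}$ times a polynomial in $\|\lambda\|$ independent of $q$. So (H3) gives the first assertion.

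The inequality follows from (\ref{weil}) and $\ip{g\Phi}\Psi=\int_K\ip{\Phi(kg)}{\Psi(k)}\,dk$. The operator $\tau_j$ either multiplies by a characteristic function or averages Heisenberg translations, so it preserves $\cB$. Finally the open sets $HKb$, $b\in B$, cover $G$, and the vectors $\omega(x)\phi_0$ span $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fact}]
The first sentence follows from Lemma \ref{maj} and (\ref{toH}). For the rest we use induction along the chain, the case $\cS=C_c^\infty(T)$ being clear. By (\ref{unfold}) we have $\cI(\Phi,\Psi)=\kappa\,\cI'(\cR\Phi,\cR\Psi)$ on $\cS^\circ$. So (\ref{eqfact}) holds there.

Let $\Phi,\Psi$ be arbitrary. By Lemma \ref{maj}, the functions $b\mapsto\ip{b\tau_i\Phi}{\tau_j\Psi}\delta^{1/2}(b)$ have an integrable majorant independent of $i,j$. Also $\|\tau_i\Phi\|\to0$ and $\|\tau_i\Psi\|\to0$ as $i\to\infty$. Hence $\cI(\tau_i\Phi,\tau_j\Psi)\to0$ uniformly in $\chi$ as $\max(i,j)\to\infty$. Applying (\ref{eqfact}) to $(\tau_i-\tau_j)\Phi$ shows that (\ref{rec}) is uniformly Cauchy. Applying it to $(1-\tau_j)\Phi$ and $(1-\tau_j)\Psi$, and letting $j\to\infty$, gives (\ref{eqfact}) in general.
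\end{proof}

\section{Uniqueness in the reductive case}\label{sec7}

\begin{pro}\label{uniq}
If $q$ is large enough, then $\cS^K=A^W\Phi_0$ and $1/Z_0\in A$.
\end{pro}

The size of $q$ enters through the following estimate.

\begin{lem}\label{near}
As $q\to\infty$, we have $\sup_{\hat T_c}|Z-1|\to0$.
\end{lem}
\begin{proof}
Let $\Psi=\tau_1\Phi_0\in\cB$. Then $\ell(\Psi)=Z-Z'$ and $\|\Psi\|^2=1-\kappa=O(t^2)$. In $\cI(\Psi,\Psi)$, bound the matrix coefficient by $\|\Psi\|^2$ on $B(\cO)$ and by $\Xi$ elsewhere. Since $\Xi=1$ on $B(\cO)$, Lemma \ref{maj} gives $\cI(\Psi,\Psi)=O(t)$. So $|Z-Z'|^2=O(t)$ by (\ref{eqfact}), and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniq}]
We prove the first assertion by induction; it is clear for $(T,1,1,0)$. Let $\Phi\in\cS^K$ and put
\[
a=\cI(\Phi,\Phi_0)/I=\ell(\Phi)/Z .
\]
This function is continuous. By the first expression it is $W$-invariant and independent of the chain.

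By induction $\cR_j\Phi=a_j\Phi_0'$ and $\cR_j\Phi_0=z_j\Phi'_0$, with $a_j,z_j\in A$. They are supported in level $j$, since $Z'$ is a unit of level $0$. Thus
\[
a=\Big(\sum_{j\ge j_0}a_j\Big)\Big(1+\sum_{j\ge1}z_j\Big)^{-1}.
\]
By Lemma \ref{near} we may assume that $\sum_{j\ge1}z_j=Z/Z'-1$ has supremum less than $1$. The inverse is then a uniformly convergent geometric series. So $\nu$ is bounded below on the Fourier support of $a$, and this support is finite in each level.

There is also a step with character $-w_0\nu$. In Step X it is the same step. In Step V it is given by the admissible vector $w_0x_0$. Hence $-w_0\nu$ is bounded below on the support. The support is $W$-stable, so $\nu$ is bounded above on it, and $a\in A^W$. This recursion involves only finitely many chains, so one bound on $q$ suffices.

The vector $\Psi=\Phi-a\Phi_0$ has $\ell(\Psi)=0$, so $\cI(\Psi,\Psi)=0$. Applying (\ref{inv2}) to $\ip{g\Psi}\Psi$ gives $\Psi=0$.

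For the second assertion we use Lemma \ref{cs} and $\ell(\cS^J)\supset A$. They show that $1/Z$ is rational and that $\sum_ww(xc/Z)\in A$ for all $x\in A$. Where $\hat T\to\hat T/W$ is \'etale the trace form is perfect, so $c/Z$ is regular there. Therefore a polar divisor of
\[
1/Z_0=(c/Z)\prod_{\alpha>0}(1-e^{\alpha^\vee})
\]
is a component of the fixed subgroup of some $w\neq1$. Unitary points are Zariski dense in such a component, while $1/Z_0$ is continuous on $\hat T_c$. So there is no polar divisor.
\end{proof}

\section{Normalization}\label{sec8}

Here the given quadruple has $\iota=1$, so $\Theta=\Theta_L$. By (\ref{eqfact}),
\[
R:=\frac{[G]}{[H]}\,L(1,\pi_\chi,\Ad)\,I(\chi)=|Z_0|^2 .
\]
Put $D=|\Sigma|+2\rk H$. The following result contains Theorem \ref{thmA}.

\begin{thm}\label{norm}
We have $R=\prod_{\theta\in\Theta}(1-te^\theta)^{-1}$. The multiset $\Theta$ has $D$ elements, all primitive in $\Lambda$. For any given chain and large $q$, each $\theta\in\Theta$ satisfies $\theta>0$ or $-\theta>0$, and
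\begin{equation}\label{Z0}
Z_0=\prod_{\theta\in\Theta,\ \theta>0}(1-te^\theta)^{-1}.
\end{equation}
\end{thm}

Let $\lambda^+\in\Lambda$ be the dominant $G$-conjugate of a cocharacter $\lambda$ of $T_H$. The calculation in Lemma \ref{maj} gives
\begin{equation}\label{series}
R=\frac{(1-t^2)^{-\rk H}}{\prod_{\alpha\in\Sigma}(1-t^2e^{\alpha^\vee})}\sum_\lambda\frac{t^{d(\lambda)}}{W_{H,\lambda}(t^2)}\sum_{w\in W}w(\bar c\,e^{\lambda^+}),
\end{equation}
where $\lambda$ runs over the dominant cocharacters of $H$. This defines a continuous function $R(\chi,t)$ for all $0\le t<1$. By the Weyl character formula,
\begin{equation}\label{first}
R=1+t\sum_{\theta\in\Theta}e^\theta+O(t^2).
\end{equation}

\begin{lem}\label{recip}
The function $R(\chi,t)$ is rational, and $R(\chi^{-1},t^{-1})=t^DR(\chi,t)$. Over $\mathbb R(t)$ its denominator is a product of factors $1\pm t^me^\theta$ with $m\ge1$ and $\theta$ primitive.
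\end{lem}
\begin{proof}
Subdivide the dominant chamber of $H$ into a fan of unimodular cones on which $d$ and $\lambda\mapsto\lambda^+$ are linear. Let $\sigma$ be a relatively open cone with generators $\lambda_i$. Then
\[
\sum_{\lambda\in\sigma}t^{d(\lambda)}e^{w\lambda^+}=\prod_i\frac{x_i}{1-x_i},\qquad x_i=t^{d(\lambda_i)}e^{w\lambda_i^+}.
\]
So $R$ is rational. The $w\lambda_i^+$ are primitive, and a coroot is primitive or twice a primitive element. The factors $1-e^{\alpha^\vee}$ give no poles, because $R$ is continuous on $\hat T_c$. This proves the claim about the denominator.

Under $(\chi,t)\mapsto(\chi^{-1},t^{-1})$, the sum over $\sigma$ becomes $(-1)^{\dim\sigma}$ times the sum over its closure. This is Stanley's reciprocity for a unimodular cone. So the weight $W_{H,\lambda}(t^2)^{-1}$ of $\lambda$ is replaced by
\[
\sum_{\bar\sigma\ni\lambda}\frac{(-1)^{\dim\sigma}}{W_{H,\sigma}(t^{-2})}=\sum_{\Pi}\frac{(-1)^{\rk H-|\Pi|}}{W_\Pi(t^{-2})}=\frac{(-1)^{\rk H}}{W_{H,\lambda}(t^2)} .
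\]
Here $\Pi$ runs over the sets of simple roots of $H$ vanishing on $\lambda$. The first equality computes the compactly supported Euler characteristic of each open face near $\lambda$. The second is Solomon's identity \cite[\S1.11]{Hu}.

The same substitution multiplies $\bar c$ by $t^{-|\Sigma|}$. It multiplies the first factor of (\ref{series}) by $(-t^2)^{\rk H}t^{2|\Sigma|}$. The total factor is $t^D$.
\end{proof}

\begin{lem}\label{pole}
The function $R(1,t)$ has a pole of order at least $D$ at $t=1$.
\end{lem}
\begin{proof}
The inner sum in (\ref{series}) is $W_{\lambda^+}(t^2)$ times the Hall--Littlewood polynomial $P_{\lambda^+}(\chi;t^2)$. By \cite{Ram,Sch}, each monomial coefficient of this polynomial is a sum of terms $t^{2i}(1-t^2)^j$, and the coefficient of $e^{\lambda^+}$ is $1$. So the inner sum is at least $1$ for $\chi=1$ and $0<t<1$. Since $d(\lambda)\ll\|\lambda\|$, we have $\sum_\lambda t^{d(\lambda)}\gg(1-t)^{-\rk H}$. The first factor of (\ref{series}) contributes a pole of order $|\Sigma|+\rk H$.
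\end{proof}

\begin{proof}[Proof of Theorem \ref{norm}]
By Lemma \ref{recip} we may write, in lowest terms,
\[
R=p(\chi,t)\prod_{i=1}^n(1-\varepsilon_it^{m_i}e^{\theta_i})^{-1},\qquad p\in\mathbb R(t)[\Lambda],\quad\varepsilon_i=\pm1,\quad m_i\ge1 .
\]
The fraction stays reduced for all but finitely many values of $t$. By Proposition \ref{uniq}, $1/R(\cdot,t)\in A$ for infinitely many $t$. So $p$ is a monomial in $\chi$. By (\ref{first}) it is a function $p(t)$ with $p(0)=1$.

For large $q$, the series $\log Z=\sum_{m\ge1}(-1)^{m-1}(Z-1)^m/m$ converges uniformly and has positive Fourier support. The same holds for $\log Z_0$. Hence $\log|p(t)|=\int\log R\,d\chi=0$ for infinitely many $t$, and $p=1$.

The functional equation now gives $\sum m_i=D$. By Lemma \ref{pole}, at least $D$ of the $\varepsilon_i$ equal $1$. Therefore $n=D$ and $\varepsilon_i=m_i=1$ for all $i$. By (\ref{first}), the $\theta_i$ are the elements of $\Theta$.

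Finally $\log R=\log Z_0+\overline{\log Z_0}$, and $\log Z_0$ has positive support. Comparing Fourier coefficients gives the last assertions.
\end{proof}

\section{Rank one functional equations}\label{sec9}

Now $\iota$ is arbitrary. The Weyl group acts on formal series through $\Lambda$. Products of $s_\alpha$-invariant elements of $\cA$ are $s_\alpha$-invariant, and so are convergent power series in such elements.

\begin{pro}\label{fe}
Let $\alpha$ be a simple root of $G$ that is not a root of $L$. There is a chain for which $\ell(\Phi)\prod_{\beta>0}(1-t^2e^{\beta^\vee})^{-1}$ is $s_\alpha$-invariant for all $\Phi\in\cS^K$.
\end{pro}

Let $y$ be a root vector for $-\alpha$, and put $x_{-\alpha}(z)=\exp(zy)\in U$.

\begin{lem}\label{adapt}
There are a chain and an $\eta\in k^\times$ with $\epsilon\circ\omega(x_{-\alpha}(z))=\psi(\eta z)\,\epsilon$.
\end{lem}
\begin{proof}
By Dynkin's theorem, $\alpha(\mathsf h)$ is $1$ or $2$. The vector $y$ is an eigenvector of $B\cap L$.

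\textbf{Case a.} Let $\alpha(\mathsf h)=2$. The function $l\mapsto(\mathsf e,\Ad(l)y)$ on $L$ is not zero, because the $L$-orbit of $\mathsf e$ is open in $\g_2$. It is left $H$-invariant and right $(B\cap L)$-semi-invariant. Since $H(B\cap L)$ is open in $L$, we get $(\mathsf e,y)\neq0$. So any chain will do.

\textbf{Case b.} Let $\alpha(\mathsf h)=1$. After Step X, the vector $y\in V$ is a $B\cap H$-eigenvector. If it is admissible, take $v=y$. Then $r\circ\omega(zy)=\psi(\pm z)\,r$, and we are done. Otherwise take any admissible $v$. The isotypic component of $y$ is self-dual and different from those of $v$ and $x_0$, so $y$ is orthogonal to $E\oplus E^-$. Thus $y$ is a $B\cap H'$-eigenvector in $V'$, and $r$ intertwines the translations along $y$. We repeat the argument with $V'$. As the chain ends with $V=0$, the vector $y$ becomes admissible at some stage.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fe}]
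Take the chain of Lemma \ref{adapt}. We may assume that $\eta$ is a unit. Let $P_\alpha=L_\alpha N^\alpha$ be the parabolic subgroup attached to $\alpha$, and put
\[
\varphi(l)=\delta_{P_\alpha}^{1/2}(l)\int_{N^\alpha}\epsilon(\Phi(ln))\,dn\qquad(l\in L_\alpha).
\]
The integral converges by Proposition \ref{ell} and the Iwasawa decomposition. The function $\varphi$ is right $L_\alpha(\cO)$-invariant, satisfies $\varphi(x_{-\alpha}(z)l)=\psi(\eta z)\varphi(l)$, and has compact support on each set $\varpi^\lambda x_\alpha(F)$. Its transform on $L_\alpha$ is $\ell(\Phi)$.

Let $\varphi_\lambda$ be the restriction of $\varphi$ to $x_{-\alpha}(F)\varpi^\lambda L_\alpha(\cO)$. It vanishes unless $m=-\ip\alpha\lambda\ge0$. For $\val z=-j<0$ we have
\[
x_\alpha(z)\in x_{-\alpha}(z^{-1})\,\varpi^{-j\alpha^\vee}L_\alpha(\cO).
\]
By the compactness of support, $\varphi_\lambda\ne0$ for only finitely many $\lambda$ in each coset of $\mathbb Z\alpha^\vee$.

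For $j\ge1$, the number $q^{-j}\int_{\val z=-j}\psi(\eta\varpi^{m-2j}z^{-1})\,dz$ equals $1-t^2$ if $j\le m$, equals $-t^2$ if $j=m+1$, and vanishes otherwise. So $\hat\varphi_\lambda$ is a multiple of
\[
(1-t^2e^{\alpha^\vee})\,(e^\lambda+e^{\lambda+\alpha^\vee}+\dots+e^{s_\alpha\lambda}).
\]
Hence $\ell(\Phi)/(1-t^2e^{\alpha^\vee})$ is $s_\alpha$-invariant. The other positive roots are permuted by $s_\alpha$, which finishes the proof.
\end{proof}

\section{The formula for a general quadruple}\label{sec10}

In this section $\nu$, $\kappa=[L]/[G]$, levels and primes refer to Step U. Since $\nu$ is a sum of roots, $\sum_ww\nu=0$. The results of \textbf{Sections \ref{sec6}--\ref{sec8}} apply to $(L,H,1,V)$.

For $\Phi\in\cS^K$, Proposition \ref{uniq} gives $\cR_j\Phi=a_j\Phi_0'$, with $a_j\in A^{W_L}$ of level $j$. So
\[
\ell(\Phi)=\Upsilon_\Phi\,Z',\qquad \Upsilon_\Phi=\sum_ja_j ,
\]
where $\Upsilon_\Phi$ is $W_L$-invariant and independent of the chain.

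\begin{lem}\label{prod}
The multiset $\Theta$ of Theorem \ref{thmB} is well defined, and (\ref{Z0}) holds for it.
\end{lem}
\begin{proof}
Write $\log Z_0=\sum b(\lambda)e^\lambda$. Its part of level $0$ is $\log Z_0'$. On nonzero levels $b$ is $W_L$-invariant and independent of the chain, and on negative levels it vanishes. On level $0$, Theorem \ref{norm} shows that $b(\lambda)+b(-\lambda)$ is the coefficient of $e^\lambda$ in
\begin{equation}\label{log}
\sum_{\theta\in\Theta_L}\sum_{n\ge1}t^ne^{n\theta}/n .
\end{equation}
So the function $b(\lambda)+b(-\lambda)$ on $\Lambda$ is $W_L$-invariant and independent of the chain. By Proposition \ref{fe} it is $W$-invariant. Since the elements of $\Theta_L$ are primitive, $W$-conjugate elements of level $0$ have the same multiplicity in $\Theta_L$.

If a $W$-orbit misses level $0$, the same argument shows that $b$ itself is constant on it. The orbit contains an element of negative level, so $b=0$ there. If an orbit meets level $0$, then $b$ is given at its points of positive level by the coefficient of (\ref{log}) at any of its points of level $0$. This is (\ref{Z0}).
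\end{proof}

In particular the series $Z$ converges absolutely on $\hat T_c$, and
\begin{equation}\label{abs}
[T]\,|Z|^2=L(\tfrac12,\pi_\chi,\Theta)/L(1,\pi_\chi,\Ad).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\Phi\in\cS^K$. The series $a=\ell(\Phi)/Z=\Upsilon_\Phi/\Upsilon_{\Phi_0}$ is $W_L$-invariant and independent of the chain. By Proposition \ref{fe} it is $W$-invariant. Its support is finite in each level, and its levels are bounded below. Since $\sum_ww\nu=0$, they are also bounded above. So $a\in A^W$, and $\Psi=\Phi-a\Phi_0$ satisfies $\cR_j\Psi=0$ for all $j$.

Suppose $\Psi\ne0$. As $G=ULK$, we can choose $l\in L$ of minimal level $j$ with $\Psi(l)\neq0$. Write $n\in N_P$ as $ul_1k_1$. From $1=f(n)=\nu(l_1)f(k_1)$ we see that $l_1$ has negative level unless $n\in N_P(\cO)$. Hence $\cR_j\Psi(l)=\delta_P^{1/2}(l)\Psi(l)\ne0$, a contradiction. So $\cS^K=A^W\Phi_0$. This module is free because $\ell(a\Phi_0)=aZ$.

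Let $\Theta^+$ consist of the positive elements of $\Theta$, and choose $\Psi_1\in\cS^J$ with $\ell(\Psi_1)=1$. For dominant $\lambda$, the vector $e_J\varpi^\lambda\Psi_1$ is the $N(\cO)$-average of $\varpi^\lambda\Psi_1$. So $\ell$ maps it to $\delta^{1/2}(\varpi^\lambda)e^{-\lambda}$. The formula now follows from Lemmas \ref{cs} and \ref{prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The vector $\Psi=\pi_0\Phi_0$ is $J$-invariant, with $e_K\Psi=\kappa\Phi_0$ and $\ell(\Psi)=Z'$. By Lemma \ref{cs},
\begin{equation}\label{const}
\sum_ww(cZ'/Z)=\kappa\,W(t^2).
\end{equation}
Let $\Phi=a\Phi_0$ and $\varphi(g)=\ip{g\Phi}\Psi$. This is a function on $J\backslash G/K$ with $\varphi(1)=\kappa\ip{a\Phi_0}{\Phi_0}$.

For $b$ of level $j$ we have $\varphi(b)=\ip{b\,\pi_j\Phi}\Psi$. By (\ref{unfold}) and Proposition \ref{fact}, the function $\varphi\,\delta^{1/2}$ is integrable on each level of $B$. The part of $\hat\varphi$ of level $j$ is $\kappa\,a_jI'$, where $\sum_ja_j=aZ/Z'$. On $B$, the function $\varphi$ vanishes on very negative levels and $\gamma$ vanishes on positive levels. So (\ref{inv2}) applies, and gives
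\[
\ip{a\Phi_0}{\Phi_0}=\int a\,\frac Z{Z'}\,I'c^{-1}d\chi=\frac{[T][H]}{[L]}\int a\,\frac{|Z|^2}{|c|^2}\;\overline{(cZ'/Z)}\,d\chi .
\]
Average over $W$ and use (\ref{const}). The result is $\frac{[T][H]}{[G]}\int a|Z|^2d\mu$, and (\ref{abs}) completes the proof.
\end{proof}

\section{Application}\label{sec11}

We work out three cases. In each of them $\dim Y=\dim H+\rk G$. In the first two, no weight of $V$ is proportional to a root, so (H2) holds.

\medskip\noindent\textbf{The reductive case left open in \cite{MWZ}.} Let
\[
H=\{(g_1,g_2,g_3)\in\mathrm{GL}_2\times\mathrm{GL}_4\times\mathrm{GL}_2:\det g_2\det g_3=1\}/\{(z,z,z^{-2})\}.
\]
Embed $H$ by $(\mathrm{diag}(g_1,g_2),g_3)$ in the corresponding quotient $G$ of $\mathrm{GL}_6\times\mathrm{GL}_2$. Take $\iota=1$ and $S=\wedge^2g_2\otimes g_3$.

The generic stabilizer on $\g/\h$ is given by $g_1=\mathrm{diag}(x,y)$ and $g_2=\mathrm{diag}(x,y,g)$. For this group, $S$ is the cotangent space of $(xy\oplus xg)\otimes g_3$, on which a Borel subgroup has a free open orbit. This gives (H1).

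Write a cocharacter as $(a;b;c)$. Let $y_1\ge y_2\ge|y_3|$ be the coordinates of $b$ in $\mathfrak{so}_6$, and let $z=|c_1-c_2|/2$. For dominant $b$, the function $d$ is smallest at $a=(b_2,b_3)$. This gives $d\ge\max(y_1,z)+\max(y_2,z)$. If this bound is zero, we may take $b=c=0$, and then $d=4|a_1|+4|a_2|-|a_1-a_2|$. So (H3) holds.

We have $d=1$ at $\pm(0;e_1;-e_2)$ and at $(e_1;e_1+e_2;-e_1-e_2)$. The corresponding dimensions add up to $12+12+20=44=|\Sigma|+2\rk H$, so these exhaust $\cL$. Theorem \ref{thmA} therefore holds with
\[
\hat\rho_G=(\wedge^3\std_6\otimes{\det}_2^{-1})\oplus(\std_6\otimes\std_2^\vee)\oplus(\std_6^\vee\otimes\std_2).
\]

\medskip\noindent\textbf{Two half-spin representations.} Let $G=\mathrm{PGSO}_{12}$, let $\iota$ have partition $(2^4,1^4)$, and take $H=(\mathrm{Sp}_4\times\mathrm{SO}_4)/\mu_2$ and $S=0$. Then $Y=\wedge^2\std\oplus(\std\otimes\std)$, and $V=\std\otimes\std$ is not polarized.

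The generic stabilizer in $\mathrm{Sp}_4\times\mathrm{SO}_4$ is isomorphic to the intersection of two general maximal tori of $\mathrm{SO}_4$. So it is trivial in $H$. A dominant cocharacter $(a_1,a_2;b_1,b_2)$ has all entries in $\mathbb Z$ or all in $\frac12+\mathbb Z$, and
\[
d=2\sum_{i,j}\max(a_i,|b_j|)-2a_1-2a_2-2b_1\ \ge\ 2\max(a_1,b_1).
\]
So (H3) holds and $\cL=\{(\frac12,\frac12;\frac12,\pm\frac12)\}$. These two cocharacters are minuscule and not conjugate in $G$. The numerator in Theorem \ref{thmB} is
\[
L(\tfrac12,\pi,\mathrm{HSpin}_{12}^+)\,L(\tfrac12,\pi,\mathrm{HSpin}_{12}^-).
\]

\medskip\noindent\textbf{A family that is not minuscule.} Let $G=\mathrm{Sp}_{2n}\times\mathrm{SO}_{2m+1}$ with $n>m$, and let $\iota$ have partition $(2n-2m,1^{2m})$ in the first factor. Take $H=\mathrm{Sp}_{2m}\times\mathrm{SO}_{2m+1}$ and $S=\std\otimes\std$. Then $V=\std\otimes(\std\oplus1)$. We scale the form on $S$ so that the quadratic space $\std\oplus1$ is hyperbolic, which gives (H2).

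The generic stabilizer on $S$ is isomorphic to a maximal torus of $\mathrm{Sp}_{2m}$, and it acts generically freely on $\g_{-1}=\std$. So (H1) holds. For dominant $(a;b)$,
\[
d=2\sum_{i,j}\max(a_i,b_j)-2\sum_{i<j}(a_i+b_i)-\sum_ib_i\ \ge\ \sum_i\big(2\max(a_i,b_i)-b_i\big).
\]
So (H3) holds and $\cL=\{(e_1;e_1'),(0;e_1')\}$. The multiset $\Theta$ consists of the $\pm e_i\pm e'_j$ with $i\le n$ and $j\le m$, once each, and the $\pm e'_j$, twice each. These are the weights of
\[
\hat\rho_G=(\std_{2n+1}\otimes\std_{2m})\oplus\std_{2m},
\]
as the conjecture on Whittaker induction predicts.

\begin{thebibliography}{99}
\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis, and A. Venkatesh. Relative Langlands duality. arXiv:2409.04677.
\bibitem{Boi} P. Boisseau. Whittaker--Shintani functions for Fourier--Jacobi models on unitary groups. arXiv:2410.01991.
\bibitem{BLV} M. Brion, D. Luna, and Th. Vust. Espaces homog\`enes sph\'eriques. {\em Invent. Math.}, 84, 1986.
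\bibitem{BK} C. Bushnell and P. Kutzko. Smooth representations of reductive $p$-adic groups: structure theory via types. {\em Proc. London Math. Soc.}, 77, 1998.
\bibitem{CS} W. Casselman and J. Shalika. The unramified principal series of $p$-adic groups. II. The Whittaker function. {\em Compositio Math.}, 41, 1980.
\bibitem{CHMZ} S. Cremonesi, A. Hanany, N. Mekareeya, and A. Zaffaroni. Coulomb branch Hilbert series and Hall--Littlewood polynomials. arXiv:1403.0585.
\bibitem{GW} D. Gaiotto and E. Witten. $S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory. {\em Adv. Theor. Math. Phys.}, 13, 2009.
\bibitem{HKP} T. Haines, R. Kottwitz, and A. Prasad. Iwahori--Hecke algebras. {\em J. Ramanujan Math. Soc.}, 25, 2010.
\bibitem{Hu} J. Humphreys. {\em Reflection groups and Coxeter groups}. Cambridge University Press, 1990.
\bibitem{II} A. Ichino and T. Ikeda. On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture. {\em Geom. Funct. Anal.}, 19, 2010.
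\bibitem{KMS} S. Kato, A. Murase, and T. Sugano. Whittaker--Shintani functions for orthogonal groups. {\em Tohoku Math. J.}, 55, 2003.
\bibitem{Kn1} F. Knop. The asymptotic behavior of invariant collective motion. {\em Invent. Math.}, 116, 1994.
\bibitem{Kn2} F. Knop. Invariant functions on symplectic representations. {\em J. Algebra}, 313, 2007.
\bibitem{Liu} Y. Liu. Refined global Gan--Gross--Prasad conjecture for Bessel periods. {\em J. Reine Angew. Math.}, 717, 2016.
\bibitem{Loh} C. J. S. Loh. Period integrals of distinguished polarised strongly tempered hyperspherical varieties. arXiv:2603.23895.
\bibitem{Mac} I. G. Macdonald. {\em Spherical functions on a group of $p$-adic type}. Ramanujan Institute, Madras, 1971.
\bibitem{MWZ} Z. Mao, C. Wan, and L. Zhang. Strongly tempered hyperspherical Hamiltonian spaces. arXiv:2405.17699.
\bibitem{Ram} A. Ram. Alcove walks, Hecke algebras, spherical functions, crystals and column strict tableaux. {\em Pure Appl. Math. Q.}, 2, 2006.
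\bibitem{Sak} Y. Sakellaridis. Spherical functions on spherical varieties. {\em Amer. J. Math.}, 135, 2013.
\bibitem{SV} Y. Sakellaridis and A. Venkatesh. Periods and harmonic analysis on spherical varieties. {\em Ast\'erisque}, 396, 2017.
\bibitem{SW} Y. Sakellaridis and J. Wang. Intersection complexes and unramified $L$-factors. {\em J. Amer. Math. Soc.}, 35, 2022.
\bibitem{Sch} C. Schwer. Galleries, Hall--Littlewood polynomials, and structure constants of the spherical Hecke algebra. {\em Int. Math. Res. Not.}, 2006.
\bibitem{Se} J.-P. Serre. {\em Trees}. Springer, 1980.
\bibitem{Shen} X. Shen. The Whittaker--Shintani functions for symplectic groups. arXiv preprint, November 2012.
\bibitem{TWZ} G. Tang, C. Wan, and L. Zhang. Anomaly-free hyperspherical Hamiltonian spaces for simple reductive groups. arXiv:2602.12637.
\bibitem{WZ} C. Wan and L. Zhang. Periods of automorphic forms associated to strongly tempered spherical varieties. arXiv:2102.03695.
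\bibitem{Xue} H. Xue. Refined global Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on symplectic groups. {\em Compos. Math.}, 153, 2017.
\end{thebibliography}

\end{document}
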